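\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{corollaryAlph}[theoremAlph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

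\begin{document}
\title[Finite fundamental groups in the optimal dimension]{Positive Ricci Curvature and Finite Fundamental Groups in the Optimal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the least dimension in which a given finite group is the fundamental group of a closed manifold of positive Ricci curvature. For the Heisenberg group modulo a large prime we show that this dimension is five. In particular, these fundamental groups fail to be uniformly virtually abelian in every dimension at least five. For an arbitrary group of order $p^s$ and large prime exponent $p$ the least dimension is $s+2$ or $s+3$, and it is $s+2$ if the group is abelian. The lower bound comes from a new homological obstruction, which is sharp in every dimension.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

A closed manifold of positive Ricci curvature has finite fundamental group, and every finite group arises in this way, since it acts freely on some $\mathrm{SU}(N)$. Much less is known in a fixed dimension. Reiser \cite{Re24} used twisted suspensions to carry the fundamental groups of spherical space forms to higher dimensions, and pointed to restrictions found by Chen--Wu \cite{CW06}. The basic restriction is due to Kapovitch--Wilking. We say that a group has \emph{length at most $\ell$} if it has a central series with $\ell$ cyclic factors. By \cite[Corollary 9.4]{KW11}, a finite fundamental group of a closed $n$-manifold with $\Ric\geq0$ has a subgroup of index at most $C(n)$ and length at most $n-1$.

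Fukaya--Yamaguchi \cite{FY92} conjectured that for non-negative sectional curvature there is even an abelian subgroup of index at most $C(n)$, and Pan--Rong \cite{PR18} conjectured the same for non-negative Ricci curvature. Bru\`e--Naber--Semola \cite{BNS25} disproved the second conjecture by $9$-dimensional examples. These are built from the groups $\Heis_m$ of upper unitriangular $3\times3$ matrices over $\Z/m$. Our first result determines the dimension in which these groups first appear.

\begin{theoremAlph}\label{T:A}
For every $m\geq2$ there is a closed $5$-manifold of positive Ricci curvature with fundamental group $\Heis_m$. If $p$ is a sufficiently large prime, then no closed manifold of dimension at most $4$ with $\Ric\geq0$ has fundamental group $\Heis_p$.
\end{theoremAlph}

Every abelian subgroup of $\Heis_p$ has index at least $p$, so the conjecture of Pan--Rong already fails in dimension $5$. The second half of Theorem \ref{T:A} is a special case of the following obstruction.

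\begin{theoremAlph}\label{T:B}
For every $n\geq2$ there is a constant $p(n)$ with the following property. Let $M^n$ be a closed manifold with $\Ric\geq0$ and finite fundamental group, and let $p\geq p(n)$ be a prime. Then every quotient of $\pi_1(M)$ of exponent $p$ has order at most $p^{n-2}$. In particular, $\dim H_1(M;\Z/p)\leq n-2$.
\end{theoremAlph}

This can be seen as a discrete counterpart of the fact that the maximal symmetry rank of closed, simply-connected $n$-manifolds of positive Ricci curvature is $n-2$ for $n\geq 4$, see \cite{Re24}. The next theorem shows that the bound is attained, and that below it there is no restriction at all.

\begin{theoremAlph}\label{T:C}
Let $n\geq4$. Each of the following groups is the fundamental group of a closed $n$-manifold of positive Ricci curvature:
\begin{enumerate}
\item every finite abelian group generated by $n-2$ elements,
\item the group $\Heis_m\times(\Z/m)^{n-5}$ for every $m\geq2$, provided $n\geq5$,
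\item every finite nilpotent group of length at most $n-3$.
\end{enumerate}
\end{theoremAlph}

\begin{corollaryAlph}\label{C:D}
\begin{enumerate}
\item Let $G$ be a group of exponent $p$ and order $p^s$, where $s\geq1$ and the prime $p$ is sufficiently large in terms of $s$. Then the least dimension of a closed manifold with $\Ric>0$ and fundamental group $G$ is $s+2$ or $s+3$. It is $s+2$ if $G$ is abelian or $s\leq3$.
\item A finite abelian group whose order has no prime factor below $p(n)$ is the fundamental group of a closed $n$-manifold with $\Ric>0$ if and only if it is generated by $n-2$ elements.
\end{enumerate}
\end{corollaryAlph}

Two questions remain open, see Remark \ref{R:open}: the choice between $s+2$ and $s+3$ in general, and the conjecture of Pan--Rong for closed $4$-manifolds.

The proof of Theorem \ref{T:B} follows the scheme of \cite{KW11}, in which one alternately rescales and passes to covers. The new ingredient is a cycle that we carry through this induction. If the group had order $p^{n-1}$, this cycle would be a hypersurface on which a certain class in $H^{n-1}(M;\Z/p)$ does not vanish. This is impossible when $\pi_1(M)$ is finite.

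The examples in Theorem \ref{T:A} are circle bundles over $4$-manifolds. Like a twisted suspension, such a $4$-manifold is obtained by surgery along short circles. The difficulty is that two independent circles in a torus have to be killed, each of which must be much shorter than the other at the place where this happens. We achieve this by gluing in two copies of the periodic Schwarzschild metric of Myers \cite{My87} and Korotkin--Nicolai \cite{KN94}. For (3) of Theorem \ref{T:C} we alternate between taking circle bundles and removing $3$-handles. The second operation builds on the surgery techniques of Sha--Yang \cite{SY91} and Anderson \cite{An92}; see also \cite{HNW25} for local modifications made possible by a small fibre.

Section \ref{S:prel} collects the results we quote, and Section \ref{S:obstr} contains the proof of Theorem \ref{T:B}. Parts (1) and (2) of Theorem \ref{T:C} are proved in Section \ref{S:five} and part (3) in Section \ref{S:nil}. We deduce Theorem \ref{T:A} and Corollary \ref{C:D} in Section \ref{S:appl}.

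\section{Preliminaries}\label{S:prel}

\subsection{Curvature formulae and deformations}

We set $\Delta=\tr\Hess$. The second fundamental form $\II$ of a boundary is taken with respect to the outward normal $\nu$, so that it is positive for a Euclidean ball. For a warped product $g+f^2d\theta^2$ on $V\times S^1$ the mixed Ricci curvatures vanish, and the others are
\begin{equation}\label{EQ:warp}
\Ric_g-\frac{\Hess f}{f}\ \text{ on }TV,\qquad -\frac{\Delta f}{f}\ \text{ on the unit vector tangent to }S^1.
\end{equation}
In dimension $N$, the conformal change $e^{-2\psi}g$ adds the tensor
\begin{equation}\label{EQ:conf}
(N-2)(\Hess\psi+d\psi^2)+\bigl(\Delta\psi-(N-2)|d\psi|^2\bigr)g
\end{equation}
to $\Ric_g$ and replaces $\II$ by $e^{-\psi}(\II-(\partial_\nu\psi)g)$.

\begin{theorem}\label{T:known}
\begin{enumerate}
\item \textup{(\cite{Pe97}, \cite{BWW19})} Suppose that two Riemannian manifolds are glued along an isometry of compact boundary components, that both have $\Ric>0$ near these components, and that the sum of the second fundamental forms is positive definite. Then the metric can be smoothed in an arbitrarily small neighbourhood of the gluing hypersurface, with $\Ric>0$ on this neighbourhood.
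\item \textup{(\cite{Eh76})} A closed connected manifold with $\Ric\geq0$ everywhere and $\Ric>0$ at one point admits a metric with $\Ric>0$.
\item \textup{(\cite[Theorem 0.1]{GPT98})} The total space of a principal torus bundle over a closed manifold with $\Ric>0$ admits a metric with $\Ric>0$ if its fundamental group is finite.
\end{enumerate}
\end{theorem}

\subsection{Limit spaces}

By a \emph{limit space} we mean a pointed Gromov--Hausdorff limit of complete $n$-manifolds $M_i$ with $\Ric\geq0$. For equivariant convergence we refer to \cite{FY92}. We will use the following facts.
\begin{itemize}
\item[(L1)] A limit space that contains a line splits off $\R$ isometrically \cite{CC96}.
\item[(L2)] The \emph{regular} points of a limit space are dense \cite{CC97}. These are the points at which all tangent cones equal a single space $\R^k$, $k\leq n$.
\item[(L3)] The isometry group of a limit space is a Lie group \cite{CN12}.
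\item[(L4)] If $(M_i,x_i)\to(\R^k,0)$, there are points $q_i\in B_1(x_i)$ such that, for every sequence $t_i\to0$, all limits of $(t_i^{-1}M_i,q_i)$ split off $\R^k$. One chooses $q_i$ where the maximal function of the error term of the harmonic splitting functions is small, see \cite[Theorem 1.3, Lemmas 1.4 and 2.1]{KW11}.
\item[(L5)] If $M^n$ is closed with $\Ric\geq0$ and $\pi_1(M)$ is finite, then $\diam\widetilde M\leq D(n)\diam M$ \cite[Theorem 8]{KW11}.
\end{itemize}

The next lemma is the classical argument of Cheeger--Gromoll.

\begin{lemma}\label{L:split}
Let $\Gamma$ be a closed group of isometries of a limit space $Y$ with $Y/\Gamma=\R^k\times K$, where $K$ is compact. Then $Y=\R^k\times\R^b\times C$ with $C$ compact, and $\Gamma$ acts as a subgroup of $\Isom(\R^b)\times\Isom(C)$ with quotient $K$.
\end{lemma}
\begin{proof}
A coordinate line of $\R^k$ lifts to a line in $Y$. The pulled back coordinate function is $1$-Lipschitz and equals arc length on this line, so it is the coordinate of the splitting given by (L1). Hence $Y=\R^k\times Y'$, where $\Gamma$ acts only on $Y'$. Write $Y'=\R^b\times C$, where $C$ contains no line. Isometries preserve this splitting, so $\Isom(C)$ acts cocompactly on $C$. If $C$ were non-compact, moving long segments back to a compact set would produce a line.
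\end{proof}

\section{The Obstruction}\label{S:obstr}

\subsection{A volume class for groups of exponent $p$}

We first construct an analogue of the volume form of a nilmanifold. The idea of obtaining group cocycles by integration goes back to van Est, see \cite{Du76}. If a manifold $Z$ carries a principal $G$-bundle and $\omega\in H^*(G;\F_p)$, we write $\langle\omega,Z\rangle$ for the corresponding characteristic number.

\begin{lemma}\label{L:volume}
Let $p$ be sufficiently large in terms of $n$. Every group $G$ of exponent $p$ and order $p^s$, $s\leq n$, has a class $\omega_G\in H^s(G;\F_p)$, defined up to a non-zero factor and equal to $1$ if $s=0$, with the following property.

Let $\phi\colon G\to\Z/p$ be an epimorphism with kernel $H$, and let $\hat Z\to Z$ be a principal $G$-bundle over a closed oriented $s$-manifold. Let $v\colon Z\to\R/\Z$ be a smooth map with regular value $0$ that lifts to a $\phi$-equivariant map $\hat v\colon\hat Z\to\R/p\Z$. Equip $Z'=v^{-1}(0)$ with the $H$-bundle $\hat v^{-1}(0)$. Then $\langle\omega_G,Z\rangle\neq0$ if and only if $\langle\omega_H,Z'\rangle\neq0$.
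\end{lemma}
\begin{proof}
By the Lazard correspondence \cite{La54}, $G$ is an $s$-dimensional nilpotent Lie algebra $\g$ over $\F_p$ with the Baker--Campbell--Hausdorff product. The map $\phi$ is linear and $H$ is an ideal. Let $\g=\g_1\supseteq\g_2\supseteq\cdots$ be the lower central series. A \emph{$j$-cube of degree $D$} is an element of
\[ \sum_k\g_k\otimes\{P\in\F_p[\tau_1,\dots,\tau_j]\mid\deg P\leq kD\}. \]
This set is a Lie algebra, hence a group, and it contains $G$. Faces are defined by setting a variable equal to $0$ or $1$. Modulo degenerate cubes we obtain a chain complex $C^D$, on which $G$ acts by left multiplication.

Multiplying a cube by a new variable cones it off to $0$. Thus every reduced cycle of $C^D$ bounds in $C^{D+1}$. By induction over skeleta, a free $G$-complex of dimension at most $s+1$ has an equivariant, augmentation preserving chain map to some $C^D$. In the same way such maps extend from subcomplexes, and any two of them are equivariantly chain homotopic. Each of these constructions raises the degree by at most $s+2$.

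Fix a basis of $\g$ and define, for an $s$-cube $c$,
\[ \vol(c)=\int_{[0,1]^s}\det\Bigl(\frac{\partial c}{\partial\tau}\Bigr)\,d\tau\in\F_p. \]
Here we integrate formally, using $\int_0^1\tau^k\,d\tau=1/(k+1)$. All degrees that occur are bounded in terms of $n$, so for large $p$ this is well defined and Stokes' formula holds. Hence $\vol$ vanishes on boundaries. It is $G$-invariant, since left and right translations have unipotent Jacobian. Pulling $\vol$ back to the $(s+1)$-skeleton of $EG$ defines $\omega_G$. The number $\langle\omega_G,Z\rangle$ can be computed from any equivariant chain map $F$ of bounded degree on the cells of $\hat Z$.

Choose $X\in\g$ with $\phi(X)=1$, and let $F'$ be an $H$-equivariant chain map from the cells of $\hat v^{-1}(0)$ to cubes in $H$. Identify $\hat v^{-1}[0,\delta]$ with $\hat v^{-1}(0)\times[0,\delta]$ and set
\[ F(e\times\{0\})=F'(e),\quad F(e\times[0,\delta])=F'(e)\cdot(\tau X),\quad F(e\times\{\delta\})=F'(e)\cdot X. \]
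On $\hat v^{-1}(1)$ equivariance forces $F(X\cdot e)=X\cdot F'(e)$. Thus the boundary of $\hat v^{-1}[\delta,1]$ is mapped to cubes in the coset $\{\phi=1\}$. We extend $F$ over $\hat v^{-1}[\delta,1]$ by cubes in this coset, and then $G$-equivariantly to $\hat Z$.

Cubes in $\{\phi=1\}$ have volume zero. If $c$ is an $(s-1)$-cube in $H$, then right translation by $-\tau X$ carries the derivatives of $c\cdot(\tau X)$ to those of $c$, together with a vector congruent to $X$ modulo $[\g,\g]\subseteq H$. For a basis of $\g$ consisting of $X$ and a basis of $H$, the volume of $c\cdot(\tau X)$ is therefore $\pm\vol_H(c)$, with a sign that depends only on the order of the variables. Hence $\langle\omega_G,Z\rangle=\pm\langle\omega_H,Z'\rangle$.
\end{proof}

\subsection{Fibre classes}

Let $M^n$ be complete and oriented with $\Ric\geq0$, and let $\hat M\to M$ be a normal covering with deck group $G$. For $q\in M$ with a lift $\hat q$, let $G(q,t)$ be the subgroup generated by the elements that displace $\hat q$ by at most $t$. Nearby points are always given nearby lifts. Over $B_{t/3}(q)$ the covering reduces to the $G(q,t)$-bundle $G(q,t)\cdot B_{t/3}(\hat q)$.

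Fix $\delta=\delta(n)>0$ so small that any two pointed $\delta$-Gromov--Hausdorff approximations from a ball of radius $10$ to $B_{10}(0)\subseteq\R^k$, $k\leq n$, differ by at most $1/100$ after composing with an orthogonal map. Suppose that $\Phi\colon B_{10t}(q)\to\R^k$ is a smooth $\delta t$-approximation. The preimage of a regular value close to $0$ is a closed oriented submanifold, and we denote its class by
\[ z(q,t)\in H_{n-k}(B_{t/3}(q);\Z). \]
Up to sign, this class does not depend on $\Phi$. Indeed, after the orthogonal correction, the linear homotopy between two choices has no zeros outside $B_{t/4}(q)$.

Fix a metric inducing the pointed Gromov--Hausdorff topology, and let $d_k(q,t)$ be the distance from $(t^{-1}M,q)$ to $(\R^k,0)$.

\begin{lemma}\label{L:eta}
There is $\eta=\eta(n)>0$ such that the following holds for all $k\leq n$.
\begin{enumerate}
\item If $d_k(q,t)\leq\eta$, there is a smooth $\delta t/2$-approximation $B_{11t}(q)\to\R^k$, and $G(q,t)=G(q,t/2)$.
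\item If a limit space $\R^k\times K$ is within distance $\eta$ of $\R^k$, then $\diam K\leq\delta/10$.
\end{enumerate}
\end{lemma}
\begin{proof}
Smooth approximations are obtained by a partition of unity. Part (2) holds by compactness, since no product $\R^k\times[0,a]$ with $a>0$ embeds isometrically in $\R^k$.

If the claim on groups fails for every $\eta$, we obtain $(M_i,q_i)\to(\R^k,0)$ and $g_i\notin G_i(q_i,1/2)$ of displacement at most $1$. Pass to an equivariant limit $(Y,\hat q,\Gamma)$ with $g_i\to g$. By Lemma \ref{L:split} the orbit of $\hat q$ is convex, so it contains a geodesic from $\hat q$ to $g\hat q$. Dividing this geodesic into four equal parts, we can write $g_i$ as a product of four elements of displacement at most $1/4+o(1)$. This is a contradiction.
\end{proof}

We call a pair $(q,t)$ \emph{$k$-flat} if $d_k(q,t)\leq\eta$. A $k$-flat pair is \emph{essential} if $W=G(q,t)$ has exponent $p$ and order $p^{n-k}$, and $\langle\omega_W,z(q,t)\rangle\neq0$. By Lemma \ref{L:eta}, the same group and the same map $\Phi$ serve for all nearby $k$-flat pairs. Hence:
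\begin{equation}\label{EQ:const}
\begin{gathered}
\text{along a path of $k$-flat pairs the group $G(q,t)$ is constant,}\\
\text{and either all or none of the pairs are essential.}
\end{gathered}
\end{equation}

\subsection{The induction}

\begin{proposition}\label{P:induction}
Let $(M_i,x_i)$ be complete oriented $n$-manifolds with $\Ric\geq0$ that converge to $(\R^k,0)$. Let $\hat M_i\to M_i$ be normal coverings whose deck groups $G_i$ have prime exponent $p_i\to\infty$ and order at most $p_i^n$. Suppose that $W_i=G_i(x_i,1)$ has order $p_i^s$. Then $s\leq n-k$. If $s=n-k$, then $(x_i,1)$ is essential for infinitely many $i$.
\end{proposition}
\begin{proof}
We use downward induction on $k$ and pass to subsequences without comment. For each fixed $R$ we have $G_i(x_i,R)=W_i$ for large $i$. Hence $\hat M_i/W_i\to M_i$ is an isometry on balls of radius tending to infinity, and we may assume that $G_i=W_i$.

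\emph{Step 1: The first scale that is not flat.} Choose $q_i$ as in (L4). Let $t_i$ be the infimum of all $t$ such that $(q_i,t')$ is $k$-flat for all $t'\in[t,1]$. Then $t_i\to0$.

If $t_i=0$, then $k=n$ by (2) of Lemma \ref{L:eta}. For small $t$ the group $G_i(q_i,t)$ is trivial and $z(q_i,t)$ is the class of a point, so the claim follows from \eqref{EQ:const}.

We may therefore assume that $t_i>0$, and we rescale $M_i$ so that $t_i=1$. By \eqref{EQ:const}, the group $W_i$ is generated by elements of displacement at most $1$ at $\hat q_i$, and it suffices to prove the claim for the pair $(q_i,1)$. By (L4) and Lemma \ref{L:eta},
\[ (M_i,q_i)\to X=\R^k\times K,\qquad 0<\diam K\leq\delta/10, \]
where $K$ is not a point because $d_k(q_i,1)=\eta$.

Choose a regular point $y\in X$ close to the base point, and let $y_i\to y$. The tangent cone at $y$ is $\R^{k'}$ with $k<k'\leq n$. In particular, this case does not occur for $k=n$. There are $\varepsilon>0$ and $\varepsilon_i\to0$ such that $(y_i,t)$ is $k'$-flat for $t\in[\varepsilon_i,\varepsilon]$ and $(\varepsilon_i^{-1}M_i,y_i)\to(\R^{k'},0)$. Set
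\[ H_i=G_i(y_i,\varepsilon)=G_i(y_i,\varepsilon_i),\qquad |H_i|=p_i^{s-a}. \]
By the induction hypothesis we have $s-a\leq n-k'$, and in the case of equality $(y_i,\varepsilon)$ is essential.

\emph{Step 2: Commutators are short.} We claim that $[W_i,W_i]\subseteq H_i$. Let $(Y,\Gamma)$ be the limit of $(\hat M_i,W_i)$. The group $\Gamma$ is nilpotent of class at most $n$. By Lemma \ref{L:split} and (L3) it lies in the product of a Euclidean group and a compact Lie group.

Such a group is virtually abelian. Indeed, the rotational and compact parts of a subgroup $\Gamma'$ of finite index lie in a torus, so the commutators of $\Gamma'$ are translations. By nilpotency the rotational parts act unipotently, hence trivially, on the span of these translations. So $\Gamma'$ acts on this factor by translations, and its commutators vanish.

The group $W_i$ is generated by at most $n$ elements of bounded displacement, which we may assume to converge. For some fixed $j\geq 1$ the $j$-th powers of the limits commute. As $p_i>j$, the $j$-th powers of the generators still generate $W_i$. Their iterated commutators of weights $2,\dots,n$ generate $[W_i,W_i]$ and converge to the identity, so they lie in $H_i$. This proves the claim.

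\emph{Step 3: The inequality.} The group $Q_i=W_i/H_i\cong(\Z/p_i)^a$ acts on $\hat M_i/H_i$, and its non-trivial elements displace the base point by at least $\varepsilon$. In the limit we obtain a discrete abelian group $Q$ acting on a space $\tilde X$ with quotient $X$. The projection $\tilde X\to X$ is an isometry near the base point.

By Lemma \ref{L:split} we have $\tilde X=\R^k\times\R^b\times C$ with $C$ compact. Since $Q$ acts properly and cocompactly on $\R^b\times C$, it is finitely generated of rank $b$. Comparing tangent cones gives $k'\geq k+b$, with equality only if $C$ is a point.

An element of $Q_i$ whose displacement is less than $\varepsilon$ is trivial. Hence, approximating a finite set of generators of $Q$ defines homomorphisms $\lambda_i\colon Q\to Q_i$ for large $i$. For the same reason, any sequence $g_i\in Q_i$ that converges to $g\in Q$ eventually equals $\lambda_i(g)$. In particular, $\lambda_i$ is onto. As $p_i\to\infty$, it follows that $a\leq b$. Altogether,
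\[ s\leq n-k'+a\leq n-k. \]

\emph{Step 4: Equality.} If $s=n-k$, then $a=b=k'-k$, the space $C$ is a point, and $s-a=n-k'$. A discrete cocompact abelian group of isometries of $\R^a$ is a lattice of translations. We may thus identify $Q$ with $\Z^a$ and $K$ with a flat torus $T^a=\R^a/\Z^a$, and $\lambda_i$ identifies $Q_i$ with $\Z^a/p_i\Z^a$. We decrease $\varepsilon$ so that $B_{11\varepsilon}(y)$ is a Euclidean ball.

Let $(u_i,v_i)\colon B_{20}(y_i)\to\R^k\times T^a$ be smooth maps that realize the convergence and send $y_i$ to $0$. We claim that, for large $i$, the holonomy in $Q_i$ of any loop $c$ in this ball is $\lambda_i([v_i\circ c])$. It suffices to consider loops $c_i$ of length at most $50$, since these generate. Their lifts subconverge to a path in $\tilde X$ from the base point to its translate by some $g\in Q$. For large $i$ the holonomy of $c_i$ is then $\lambda_i(g)$, and $[v_i\circ c_i]=g$. This proves the claim.

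Hence $v_i$ lifts to a $W_i$-equivariant map to $\R^a/p_i\Z^a$ that sends $\hat y_i$ to $0$. A regular fibre $Z$ of $u_i$ represents $\pm z(q_i,1)$, and a regular fibre $Z'\subseteq Z$ of $(u_i,v_i)$ close to $y_i$ represents $\pm z(y_i,\varepsilon)$. We pass from $Z$ to $Z'$ by fixing the $a$ components of $v_i$ one after another at generic values close to $0$, and apply Lemma \ref{L:volume} each time. Since $\langle\omega_{H_i},Z'\rangle\neq0$ by Step 1, we obtain $\langle\omega_{W_i},Z\rangle\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
Suppose that there are closed manifolds $M_i$ with $\Ric\geq0$, primes $p_i\to\infty$, and quotients $G_i$ of the finite groups $\pi_1(M_i)$ that have exponent $p_i$ and order at least $p_i^{n-1}$. After passing to double covers we may assume that $M_i$ is oriented. For large $i$ the group $G_i$ has no proper subgroup of index at most $C(n)$, so $|G_i|=p_i^{n-1}$ by \cite[Corollary 9.4]{KW11}.

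Normalize $\diam M_i=1$ and pass to a limit $X$. Let $y\in X$ be a regular point with tangent cone $\R^k$. Then $k\geq1$. Choose $y_i$, $\varepsilon$, $\varepsilon_i$ and $H_i$ as in Step 1 above. The cosets of $H_i$ in $G_i$ give $\varepsilon$-separated points in $\hat M_i/H_i$. By (L5) and volume comparison their number is bounded, so $H_i=G_i$ for large $i$.

Proposition \ref{P:induction} now shows that $k=1$, and that for some $i$ the class $\omega_{G_i}$, pulled back to $M_i$, is non-zero on an integral $(n-1)$-cycle. But $H_{n-1}(M_i;\Z)\cong H^1(M_i;\Z)=0$.
\end{proof}

\section{Examples in Dimensions Four and Five}\label{S:five}

Fix $m\geq2$ and $N\geq1$. Let $\Z^2$ act on $S^2\times\R^2$, where $S^2$ is the Riemann sphere, by
\begin{equation}\label{EQ:action}
(j,k)\cdot(\zeta,x,y)=\bigl(e^{2\pi i(j+k)/m}\zeta,\ x+j,\ y+k\bigr).
\end{equation}
The quotient $E$ is an $S^2$-bundle over $T^2$. For $\zeta\neq0,\infty$, the lines in the $x$- and $y$-directions close up to embedded circles representing $(m,0)$ and $(0,m)$ in $\pi_1(E)=\Z^2$.

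\begin{proposition}\label{P:four}
There is a closed $4$-manifold $B$ with $\Ric>0$ that is obtained from $E$ by surgery along $N$ parallel circles in the class $(m,0)$ and $N$ parallel circles in the class $(0,m)$.
\end{proposition}

We assemble $B$ from two caps and a middle piece. All of them depend on a small parameter $\sigma>0$.

\subsection{The caps}

Let $(\rho,\varphi,z)$ be cylindrical coordinates on $\R^3$. Set
\begin{gather*}
U_0(\rho,z)=-\frac12\int_{-\sigma/2}^{\sigma/2}\frac{dt}{\sqrt{\rho^2+(z-t)^2}},\\
U(\rho,z)=U_0(\rho,z)+\sum_{j\neq0}\Bigl(U_0(\rho,z-j)+\frac{\sigma}{2|j|}\Bigr).
\end{gather*}
The function $U$ is even and $1$-periodic in $z$. It is harmonic outside the rods $\{\rho=0,\ |z-j|\leq\sigma/2\}$, $j\in\Z$. Define $\gamma$ by
\[ \gamma_\rho=\rho(U_\rho^2-U_z^2),\qquad\gamma_z=2\rho U_\rho U_z,\qquad\gamma(0,1/2)=0. \]
The periodic Schwarzschild metric is the Ricci-flat metric
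\begin{equation}\label{EQ:MKN}
e^{2U}dx^2+e^{-2U}\bigl(e^{2\gamma}(d\rho^2+dz^2)+\rho^2d\varphi^2\bigr),
\end{equation}
see \cite{My87,KN94}, and \cite{KRWY24} for the Riemannian setting. It is periodic in $z$ and smooth along the axis between the rods.

Near a rod, \eqref{EQ:MKN} is a distorted Schwarzschild metric of mass $\sigma/2$ in the sense of \cite{GH82}. The distorting potential $U-U_0$ takes the same value $u_0=O(\sigma)$ at both ends of the rod. The metric therefore closes up smoothly if $x$ has period
\[ \ell=4\pi\sigma e^{-2u_0}. \]
Each rod then becomes a $2$-sphere over which the $x$-circle collapses. Topologically, the space is obtained from $\R^3\times S^1$ by one surgery along an $x$-circle for each rod.

We need the asymptotics uniformly in $\sigma$. Expanding the density of the rods in a Fourier series gives
\[ U=\sigma\log\rho+u_\infty+\sum_{j\geq1}a_jK_0(2\pi j\rho)\cos(2\pi jz),\qquad|a_j|\leq2\sigma, \]
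where $K_0$ is the modified Bessel function. Evaluating at $\rho=1$ shows that $u_\infty=O(\sigma)$. On the segment $\{z=1/2,\ \rho\leq1\}$ we have $|\nabla U|=O(\sigma)$. Integrating the equations for $\gamma$ thus gives, for $\rho\geq1$,
\begin{equation}\label{EQ:asym}
U=\sigma\log\rho+u_\infty+O(e^{-\rho}),\qquad\gamma=\sigma^2\log\rho+\gamma_\infty+O(e^{-\rho}),
\end{equation}
with $\gamma_\infty=O(\sigma^2)$. The error estimates also hold for derivatives.

\begin{lemma}\label{L:cap}
Let $\sigma$ be small and $\rho_1\geq1/\sigma$. The region $\{\rho\leq\rho_1\}$ has a metric with $\Ric\geq0$, and $\Ric>0$ near the boundary, which is invariant under translations in $x$ and integral translations in $z$. Its boundary is flat, with orthogonal flat coordinates $x,z,\varphi$, and has the following properties.
\begin{enumerate}
\item The length of the $x$-circle, divided by the length of a unit $z$-interval, is $A_\sigma\rho_1^{2\sigma-\sigma^2}$, where $A_\sigma=(4\pi+o(1))\sigma$ does not depend on $\rho_1$.
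\item Let $2\pi c$ be the length of the $\varphi$-circle and set $\vartheta=e^{-\gamma_\infty}\rho_1^{-\sigma^2}$. The coordinate directions $x,z,\varphi$ are principal directions, and $c$ times the principal curvatures equals
\[ \vartheta\cdot(\sigma,\ \sigma^2-\sigma,\ 1-\sigma)+O(\sigma^3). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Set $t=\rho/\rho_1$, and let $R$ be $\rho_1$ times the value of $e^{\gamma-U}$ at $(\rho_1,0)$. For $t\in[1/4,1]$, equation \eqref{EQ:asym} shows that $|\nabla t|$ is comparable to $1/R$ and $|\Hess t|=O(R^{-2})$, uniformly in $\sigma$ and $\rho_1$.

Let $\psi(t)=\exp(-A/(t-1/4))$ for $t>1/4$ and $\psi=0$ otherwise. For a large fixed constant $A$ the derivative $\psi''$ dominates $\psi'$. By \eqref{EQ:conf}, multiplying \eqref{EQ:MKN} by $e^{-2\sigma^3\psi}$ yields a metric with $\Ric\geq0$. For $t\in[1/2,1]$ its Ricci curvatures are at least a fixed positive multiple of $\sigma^3R^{-2}$.

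We now cut off the error terms in \eqref{EQ:asym} on $t\in[1/2,3/4]$. This changes the Ricci curvatures by $O(\rho_1^2e^{-\rho_1/2})R^{-2}=o(\sigma^3)R^{-2}$, so they remain positive. Near the boundary, and up to the conformal factor, the lengths in the directions $x,z,\varphi$ are now
\[ \ell e^{u_\infty}\rho^\sigma,\qquad e^{\gamma_\infty-u_\infty}\rho^{\sigma^2-\sigma},\qquad2\pi e^{-u_\infty}\rho^{1-\sigma}, \]
and radial arc length is $e^{\gamma_\infty-u_\infty}\rho^{\sigma^2-\sigma}d\rho$. This gives (1) and (2).
\end{proof}

The cap is concave in the $z$-direction. What makes the gluing possible is that the sum of the first two entries in (2) is positive, of order $\sigma^2$.

\subsection{The middle piece}

On $S^2$ consider the functions
\[ h=\frac{\zeta^m-1}{\zeta^m+1},\qquad w=\log|h|. \]
They are invariant under rotation by $2\pi/m$, while rotation by $\pi/m$ sends $h$ to $1/h$. For $w_0>0$, the surface $\Sigma=\{|w|\leq w_0\}$ is a sphere with $2m$ discs removed, and $w$ is harmonic on $\Sigma$. We equip $\Sigma$ with the conformal metric
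\[ g_\Sigma=e^{2\lambda}\Bigl|\frac{dh}{h}\Bigr|^2,\qquad\lambda=-\Bigl(1-\frac1m\Bigr)\log|h-h^{-1}|-\frac{\sqrt{1+w^2}}{2m}. \]
Since $h-h^{-1}=-4\zeta^m/(\zeta^{2m}-1)$, this metric is smooth at $\zeta=0,\infty$. Away from these two points its curvature is $\frac{1}{2m}e^{-2\lambda}(1+w^2)^{-3/2}>0$.

We modify $g_\Sigma$ in two ways, keeping its conformal class and its invariance under rotation by $\pi/m$. First, a small change near $0$ and $\infty$ makes the curvature positive everywhere. Second, we have $\log|h-h^{-1}|=|w|+O(e^{-2|w|})$. For large $w_0$ we can therefore cut off the error term on $w_0-2\leq|w|\leq w_0-1$ and keep the curvature positive. Near $\partial\Sigma$ the function $\lambda$ then depends only on $w$, and
\[ \vartheta_0:=\lambda'(-w_0)<1-\frac1{2m}. \]
We fix such a $w_0$. Each boundary circle has length $2\pi c_0$, where $c_0=e^{\lambda(w_0)}$.

For $0<\tau\leq2\sigma$ and $L>0$ consider the metric
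\begin{equation}\label{EQ:middle}
g_\Sigma+a^2dx^2+b^2dy^2,\qquad a=Le^{\tau w-\sigma^3w^2},\quad b=Le^{-\tau w-\sigma^3w^2},
\end{equation}
on $\Sigma\times\R^2$. Its mixed Ricci curvatures vanish. On $T\Sigma$ its Ricci tensor is $\Ric_{g_\Sigma}+O(\sigma)$. In the $x$-direction the Ricci curvature is
\[ -\Delta\log a-\langle\nabla\log(ab),\nabla\log a\rangle=\sigma^3|\nabla w|^2\bigl(2+4w(\tau-2\sigma^3w)\bigr), \]
and for the $y$-direction one replaces $\tau$ by $-\tau$. For small $\sigma$ we thus have $\Ric\geq0$, and $\Ric>0$ near the boundary.

The metric \eqref{EQ:middle} is invariant under the action \eqref{EQ:action}. The quotient $O\subseteq E$ has two boundary components $\{w=\pm w_0\}$. Each is the product of a circle with the torus $\R^2/\langle(m,0),(-1,1)\rangle$.

\subsection{Gluing}

\begin{proof}[Proof of Proposition \ref{P:four}]
We divide the region of Lemma \ref{L:cap} by the isometry $(x,z)\mapsto(x-\ell/m,z+N)$ and attach it to the boundary component $\{w=-w_0\}$ of $O$. The $\varphi$-circle is identified with a component of $\partial\Sigma$, the $x$-circle with $(m,0)$, and the screw motion with $(-1,1)$. Set
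\[ \tau=\vartheta\cdot(\sigma-\sigma^2/2), \]
where $\vartheta$ is the function of $\rho_1$ from Lemma \ref{L:cap}.

We scale the cap so that $c=c_0$, and we choose $L$ so that the $x$-circles have the same length. The boundaries are then isometric if
\[ A_\sigma\rho_1^{2\sigma-\sigma^2}=Nm\,e^{-2\tau w_0}. \]
For small $\sigma$ the right-hand side lies in $[Nm/2,Nm]$. The left-hand side is close to $0$ at $\rho_1=1/\sigma$ and tends to infinity with $\rho_1$. Hence there is a solution $\rho_1\geq1/\sigma$. It satisfies $\sigma\log\rho_1=O(\log(1/\sigma))$, so $\vartheta\to1$ as $\sigma\to0$.

With respect to the outward normal of $O$, the principal curvatures of $\{w=-w_0\}$, multiplied by $c_0$, are $(-\tau,\tau,-\vartheta_0)+O(\sigma^3)$. Adding those of the cap, we obtain
\[ \Bigl(\frac{\vartheta\sigma^2}{2},\ \frac{\vartheta\sigma^2}{2},\ \vartheta(1-\sigma)-\vartheta_0\Bigr)+O(\sigma^3). \]
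All three entries are positive for small $\sigma$.

Rotating $\Sigma$ by $\pi/m$ and exchanging $x$ and $y$ defines an isometry of $O$ that swaps the boundary components. We can therefore attach a second copy of the cap along $\{w=w_0\}$. By (1) and (2) of Theorem \ref{T:known}, the resulting closed manifold $B$ admits a metric with $\Ric>0$. Each cap is obtained from the corresponding component $D^2\times T^2$ of $E\setminus O$ by $N$ surgeries, so $B$ has the stated form.
\end{proof}

\begin{proof}[Proof of (1) and (2) of Theorem \ref{T:C}]
Let $B_1$ be the result of the first surgery in each of the two families, so that $\pi_1(B_1)=(\Z/m)^2$. The remaining circles are null-homotopic in $B_1$. Hence $B$ is the connected sum of $B_1$ and $2N-2$ linear $S^2$-bundles over $S^2$.

Let $P_0\to E$ be the pull-back of the circle bundle of Euler number $1$ over $T^2$. Then $\pi_1(P_0)$ is the integral Heisenberg group, with generators $\alpha,\beta$ that project to $(1,0),(0,1)$. We trivialize $P_0$ over tubular neighbourhoods of the two surgery circles so that these circles lift to $\alpha^m$ and $\beta^m$. The bundle then extends trivially over the two copies of $D^2\times S^2$ to a bundle $P_1\to B_1$. By van Kampen's theorem,
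\[ \pi_1(P_1)=\langle\alpha,\beta\mid[\alpha,\beta]\text{ is central},\ \alpha^m=\beta^m=1\rangle. \]
In this group $[\alpha,\beta]^m=[\alpha^m,\beta]=1$, so its order is at most $m^3$. Since it surjects onto $\Heis_m$, it is isomorphic to $\Heis_m$.

Let $e\in H^2(B;\Z)$ be the Euler class of $P_1$, extended by zero over the other summands. For large $N$ choose classes $e_1,\dots,e_{n-4}$, supported on distinct $S^2$-bundle summands, each of which is $m$ times a primitive class. The principal torus bundles over $B$ with Euler classes $(e_1,\dots,e_{n-4})$ and $(e,e_1,\dots,e_{n-5})$ have dimension $n$. Their fundamental groups are $(\Z/m)^{n-2}$ and $\Heis_m\times(\Z/m)^{n-5}$, respectively, and they admit metrics with $\Ric>0$ by (3) of Theorem \ref{T:known}.

Finally, every finite abelian group generated by $n-2$ elements is a subgroup of some $(\Z/m)^{n-2}$, so it is the fundamental group of a covering space.
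\end{proof}

\section{Nilpotent Groups of Length $n-3$}\label{S:nil}

\begin{definition}
A compact connected manifold $V$ with non-empty boundary is \emph{admissible} if it has a metric $g$ with $\II>0$ and a function $f>0$ such that $\hat g=g+f^2d\theta^2$ has positive Ricci curvature on $V\times S^1$.
\end{definition}

By \eqref{EQ:warp}, the curvature condition reads
\begin{equation}\label{EQ:adm}
f\Ric_g-\Hess f>0,\qquad\Delta f<0.
\end{equation}
Note that these inequalities are linear in $f$.

\subsection{Closing up the boundary}

The following lemma is a version of Perelman's doubling construction \cite{Pe97}.

\begin{lemma}\label{L:collar}
An admissible manifold $V$ carries a pair $(g,f)$ satisfying \eqref{EQ:adm} such that, on a collar, $g=ds^2+g_s$ with $s\leq0$, the family $g_s$ is even in $s$, and $\partial_sg_s\geq0$ and $\Ric_g>0$.
\end{lemma}
\begin{proof}
Write the given metric as $ds^2+g_s$ on a thin collar. For a large constant $\beta$ the tensor $D=\frac12\partial_sg_s+(\partial_s\log f+\beta)f^2d\theta^2$ is positive definite on the level sets of $s$ in $V\times S^1$.

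For small $t>0$ choose a smooth convex function $y(s)$ that vanishes for $s\leq-t$, is affine near $0$, and has $y(0)=1$. Then $y'\geq y/t$. The function $\chi(s)=s-\int_{-t}^sy$ is even near $0$. We replace $g_s$ by $g_{\chi(s)}$ and $f$ by $f(\chi(s),\cdot)e^{-\beta(s-\chi(s))}$.

We compare the new level metric at $s$ with the old one at $\chi(s)$, after rescaling the circle by a constant. The first $s$-derivative changes by $O(y)$ and the second by $-2y'D+O(y)$. Hence the Ricci tensor of $\hat g$ changes by
\[ y'\bigl((\tr D)\,ds^2+D\bigr)+O(y), \]
which is non-negative for small $t$. The same computation for $g$ alone shows that $\Ric_g>0$ near $s=0$.
\end{proof}

\begin{lemma}\label{L:close}
If $V$ is admissible, then $\partial(V\times D^2)$ admits a metric with $\Ric>0$. Its fundamental group is $\pi_1(V)$.
\end{lemma}
\begin{proof}
Take $(g,f)$ as in Lemma \ref{L:collar} and set $d=-s$. On a thin collar we have $\Ric_g>0$ and $\Hess d\leq0$, so $\sin d$ satisfies \eqref{EQ:adm} for $d>0$.

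Let $\mu(a,b)$ be a smooth, concave, non-decreasing function, homogeneous of degree one, which equals $\min(a,b)$ whenever $a/b\notin[1/2,2]$. For small $\varepsilon>0$ the function $f_1=\mu(\varepsilon f,\sin d)$ equals $\varepsilon f$ at the inner end of the collar, and we extend it by $\varepsilon f$. Denoting the partial derivatives of $\mu$ by $\mu_1,\mu_2\geq0$, we have
\[ f_1=\mu_1\varepsilon f+\mu_2\sin d,\qquad\Hess f_1\leq\mu_1\varepsilon\Hess f+\mu_2\Hess\sin d. \]
Hence $f_1$ satisfies \eqref{EQ:adm} in the interior of $V$.

Near $\partial V$ we have $f_1=\sin d$. Thus $g+f_1^2d\theta^2$ is a smooth metric on $V\times S^1\cup\partial V\times D^2$, and near $d=0$ its Ricci curvatures are bounded below by a positive constant. The last claim follows from van Kampen's theorem.
\end{proof}

For example, if $V$ is a closed manifold $M$ with a disc removed, then $\partial(V\times D^2)$ is the suspension $\Sigma_0M$ of \cite{Re24}.

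\subsection{Constructing admissible manifolds}

\begin{lemma}\label{L:lens}
A $3$-dimensional lens space with an open ball removed is admissible.
\end{lemma}
\begin{proof}
We use \cite[Lemma 3.3]{Re24} with $n=3$. For each $\lambda\in(0,1)$ it provides functions $\varphi>0$ and $f$ on an interval $[0,s_\lambda]$, with $f>0$ for $s>0$, such that
\[ ds^2+\varphi^2ds_2^2+f^2d\theta^2 \]
has $\Ric>0$ for $0<s<s_\lambda$. At $s=0$, the function $\varphi$ is even and $f$ is odd with $f'(0)=1$. Near $s_\lambda$ the metric $ds^2+\varphi^2ds_2^2$ has constant positive curvature, $\varphi'(s_\lambda)=\lambda$, and all derivatives of $f$ vanish at $s_\lambda$.

For $\lambda$ close to $1$ we can use this to replace a ball in a suitably scaled round lens space, extending $f$ by a constant. Then \eqref{EQ:adm} holds for $s>0$, except that we only have $\Delta f\leq0$ on the round part.

Multiply $\hat g$ by $e^{-2\varepsilon s\chi(s)}$, where $\chi$ is a cut-off function that equals $1$ near $0$ and is supported in $[0,s_\lambda/2]$. Near $s=0$ we have $\Delta_{\hat g}s=1/s+O(1)$, and $\Hess_{\hat g}s$ is bounded below. By \eqref{EQ:conf} the curvature inequalities persist for small $\varepsilon>0$. The boundary of $V=\{s\geq s_1\}$, which includes the round part, now has principal curvatures of the sign of $\varepsilon-\varphi'/\varphi$. They are positive for small $s_1>0$. Finally, we add to $f$ a small multiple of a function $u$ on $V$ with $\Delta u=-1$.
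\end{proof}

The next lemma adapts the argument of \cite{GPT98} to manifolds with boundary.

\begin{lemma}\label{L:bundle}
Let $V$ be admissible and let $P\to V$ be a principal circle bundle whose real Euler class is non-zero. Then $P$ is admissible.
\end{lemma}
\begin{proof}
On $(V\times S^1,\hat g)$ every real cohomology class has a unique closed and coclosed representative $\Omega$ with $\iota_\nu\Omega=0$ along the boundary, see \cite{Sc95}. We apply this to the curvature class of $P$. By uniqueness $\Omega$ is $\mathrm{O}(2)$-invariant, so it is pulled back from $V$. Let $A$ be a connection form on $P$ with $dA=\Omega$.

The function $q=\frac14\sum_{i,j}\Omega(e_i,e_j)^2$, where $(e_i)$ is an orthonormal basis, does not vanish identically. Hence there are constants $c,c'>0$ for which the Neumann problem
\[ \Delta_{\hat g}u=q-c,\qquad\partial_\nu u=c' \]
has an $S^1$-invariant solution $u$. For small $t>0$ set $g_P=g+t^2e^{2t^2u}A^2$, and let $T$ be the unit vector tangent to the fibres of $P$.

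We apply \cite[Lemma 1.3]{GPT98}, see also \cite[Lemma 2.2]{Re24}, to the bundle $P\times S^1\to V\times S^1$. For horizontal vectors $X,Y$, the metric $g_P+f^2d\theta^2$ satisfies
\begin{gather*}
\Ric(T,T)=ct^2+O(t^4),\qquad\Ric(T,X)=O(t^3),\\
\Ric(X,Y)=\Ric_{\hat g}(X,Y)+O(t^2).
\end{gather*}
This is positive definite for small $t$. On $\partial P$ the horizontal part of $\II$ is that of $\partial V$, and $\II(T,T)=c't^2>0$. The mixed terms vanish because $\iota_\nu\Omega=0$.
\end{proof}

\begin{proposition}\label{P:drill}
Let $V$ be admissible and let $K\subseteq V$ be a compact, neatly embedded submanifold of codimension $3$. Then the complement of an open tubular neighbourhood of $K$, with corners rounded, is admissible.
\end{proposition}
\begin{proof}
Take $(g,f)$ as in Lemma \ref{L:collar}, and isotope $K$ to be a product in the collar. Then $g$ and $K$ extend smoothly to the double of $V$. Let $r$ be the distance to the doubled submanifold. On a tube around it, let $g_E$ be the restriction of $g$ to the tangent spaces of the fibres of the nearest point projection, extended by zero on their orthogonal complements. This tensor is smooth, and $\Hess r=(g_E-dr^2)/r+O(1)$.

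We first work on $\{t<r\leq r_0\}$, where $r_0$ is small and $t\ll r_0$. All constants $C$ and all $O$-terms are independent of $t$ and $r_0$.

\emph{Step 1: Inserting a Schwarzschild metric.} Set
\[ \mu=\frac tr,\quad b=(1+\mu)^2,\quad F=\frac{1-\mu}{1+\mu},\qquad g_1=g+(b^2-1)g_E,\quad f_1=Ff. \]
In the \emph{model case}, where $V=K\times\R^3$ is flat and $f=1$, the metric $\hat g_1$ is the product of $K$ with the Riemannian Schwarzschild metric. It is therefore Ricci-flat.

We compare a point of $V$ with a point of the model at the same distance $r$, by a linear isometry that matches $g_E$ and $dr$. Let $\nabla$ be the connection of $g$. Then $g_1$ agrees with the model, and $\nabla g_1$ and $\nabla^2g_1$ agree with it up to $O(\mu)$ and $O(\mu/r)$, respectively. Moreover, $|\nabla g_1|=O(\mu/r)$ and $g\leq g_1\leq16g$. The difference $\Ric_{g_1}-\Ric_g$ is a universal expression in $g_1$ that is linear in $\nabla^2g_1$ and quadratic in $\nabla g_1$. It therefore equals its model value up to $O(\mu/r)$.

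In the same way, $\Hess_{g_1}f=\Hess_gf+O(\mu/r)$, and for any function $u(r)$ the tensor $\Hess_{g_1}u$ equals its model value up to $O(|u'|)$. Since $F'=O(\mu/r)$, formula \eqref{EQ:warp} gives
\begin{equation}\label{EQ:loss}
\Ric_{\hat g_1}\geq-\frac{C\mu}{rF}\,\hat g_1.
\end{equation}

\emph{Step 2: A conformal correction.} Let $N=\dim V+1$ and $\delta=1/N$, and set
\[ \psi=\frac{t^{\delta/2}r^{1-\delta}}{1-\delta},\qquad g_2=e^{-2\psi}g_1,\qquad f_2=e^{-\psi}f_1. \]
Up to $O(\psi')$, the eigenvalues of $\Hess_{\hat g_1}\psi$ are $\psi'/(b^2r)$ times
\[ -\delta+\frac{2\mu}{1+\mu},\qquad F,\qquad\frac{2\mu}{1-\mu^2},\qquad0. \]
They belong to the radial direction, the two spherical directions, the circle, and the directions of $K$, respectively. Each of these numbers is at least $-\delta$, and their sum, with multiplicities, is $2/(1-\mu^2)-\delta$. Since $r\psi'\leq\sqrt r$, for small $r_0$ the tensor \eqref{EQ:conf} is at least
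\[ \frac{\psi'}{b^2r}\Bigl(\frac2{1-\mu^2}-(N-1)\delta-C\sqrt r\Bigr)\hat g_1\geq\frac{\psi'}{2b^2r(1-\mu^2)}\,\hat g_1\geq\frac{\psi'}{128\,rF}\,\hat g_1. \]
We have $\mu\leq\mu^\delta=t^{\delta/2}\psi'$. For small $t$ this gain therefore exceeds the loss in \eqref{EQ:loss}, and $\Ric_{\hat g_2}>0$.

We now fix $r_0$ and cut off $\mu$ and $\psi$ on $\{r_0\leq r\leq2r_0\}$. There $(g_2,f_2)$ converges smoothly to $(g,f)$ as $t\to0$. Thus \eqref{EQ:adm} holds on all of $V\cap\{r>t\}$ for small $t$.

\emph{Step 3: The boundary.} The hypersurface $\{r=t\}$ is totally geodesic in the model, so its second fundamental form for $g_1$ is $O(1)$. Since $\psi'(t)=t^{-\delta/2}\to\infty$, it is a strictly convex boundary of $\{r\geq t\}$ for $g_2$ when $t$ is small. The same is true for $\{r=t_1\}$ with $t_1$ slightly larger than $t$, and $f_2>0$ on $V'=V\cap\{r\geq t_1\}$.

The metric $g_2$ is invariant under the reflection of the double. Hence the face $V'\cap\partial V$ is totally geodesic and meets $\{r=t_1\}$ orthogonally. A small conformal change makes this face strictly convex as well. Near the corner, both faces then have defining functions with positive definite Hessian. A regularized maximum of these functions rounds the corner and keeps the boundary strictly convex.
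\end{proof}

\subsection{Central extensions}

\begin{proof}[Proof of (3) of Theorem \ref{T:C}]
Allowing trivial factors, we may assume that the group $G$ has a central series with exactly $n-3$ cyclic factors. We obtain quotients $G_1,\dots,G_{n-3}=G$, where $G_1$ is cyclic and $G_{j+1}$ is a central extension of $G_j$ by a cyclic group.

We construct admissible manifolds $V_j$ of dimension $j+2$ with $\pi_1(V_j)\cong G_j$ that have handle decompositions with handles of index at most $3$. The manifold $V_1$ is provided by Lemma \ref{L:lens}.

Given $V_j$, we introduce a cancelling pair of handles of indices $2$ and $3$, and then remove all $3$-handles. Their cocores have codimension $3$, so the resulting manifold $V_j'$ is admissible by Proposition \ref{P:drill}. It is homotopy equivalent to $X\vee S^2$, where $X$ is the complex of a presentation $\langle x_i\mid R_k\rangle$ of $G_j$.

Let the kernel of $G_{j+1}\to G_j$ be generated by an element $z$ of order $m$. Choose lifts $\tilde x_i\in G_{j+1}$ and write $R_k(\tilde x)=z^{a_k}$. Let $V_{j+1}\to V_j'$ be the circle bundle whose Euler cocycle takes the value $a_k$ on the $k$-th $2$-cell and the value $m$ on $S^2$. Its real Euler class is non-zero, so $V_{j+1}$ is admissible by Lemma \ref{L:bundle}. Over a handle of index $i\leq2$ the bundle consists of an $i$-handle and an $(i+1)$-handle, so $V_{j+1}$ has a handle decomposition as required.

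For a suitable generator $t$ of the fundamental group of the fibre,
\[ \pi_1(V_{j+1})=\langle x_i,t\mid t\text{ is central},\ R_k(x)=t^{a_k},\ t^m=1\rangle. \]
The homomorphism to $G_{j+1}$ given by $x_i\mapsto\tilde x_i$ and $t\mapsto z$ maps $\langle t\rangle$ isomorphically onto $\langle z\rangle$ and induces the identity on the quotient $G_j$. Hence it is an isomorphism.

By Lemma \ref{L:close}, the $n$-manifold $\partial(V_{n-3}\times D^2)$ has a metric with $\Ric>0$ and fundamental group $G$.
\end{proof}

\section{Applications}\label{S:appl}

\begin{proof}[Proof of Theorem \ref{T:A}]
The first statement is (2) of Theorem \ref{T:C} with $n=5$. For an odd prime $p$, the group $\Heis_p$ has exponent $p$ and order $p^3$, so the second statement follows from Theorem \ref{T:B}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:D}]
In (1), Theorem \ref{T:B} excludes all dimensions below $s+2$ once $p$ is large. A group of order $p^s$ has length at most $s$, so it occurs in dimension $s+3$ by (3) of Theorem \ref{T:C}. Abelian groups occur in dimension $s+2$ by (1) of Theorem \ref{T:C}, or as fundamental groups of lens spaces if $s=1$. The only non-abelian group of exponent $p$ with $s\leq3$ is $\Heis_p$, which is covered by Theorem \ref{T:A}.

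For (2), note that a finite abelian group that is not generated by $n-2$ elements surjects onto $(\Z/p)^{n-1}$ for a prime $p$ dividing its order. This is excluded by Theorem \ref{T:B}. The converse follows from (1) of Theorem \ref{T:C} for $n\geq4$, and from $S^2$ and lens spaces for $n=2,3$.
\end{proof}

\begin{remark}\label{R:open}
For large $p$, Corollary \ref{C:D} decides which groups of exponent $p$ occur in dimension $n$, except for those of order exactly $p^{n-2}$ when $n\geq6$. We do not know whether all of these occur.

Theorem \ref{T:B} also applies to finite covers, so it bounds all subquotients of exponent $p$. It does not exclude groups such as the non-abelian group $\Z/p^2\rtimes\Z/p$ in dimension $4$. It therefore remains open whether the fundamental groups of closed $4$-manifolds of positive Ricci curvature are uniformly virtually abelian.
\end{remark}

\begin{thebibliography}{99}
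\bibitem{An92} M.~T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992).
\bibitem{BWW19} B.~Botvinnik, M.~Walsh and D.~J. Wraith, \emph{Homotopy groups of the observer moduli space of Ricci positive metrics}, Geom. Topol. 23 (2019).
\bibitem{BNS25} E.~Bru\`e, A.~Naber and D.~Semola, \emph{Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature}, arXiv:2504.09603.
\bibitem{CC96} J.~Cheeger and T.~H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{CC97} J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem{CW06} W.-H. Chen and J.-Y. Wu, \emph{Ricci curvature, diameter and fundamental groups}, arXiv:math/0502281.
\bibitem{CN12} T.~H. Colding and A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
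\bibitem{Du76} J.~L. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology 15 (1976).
\bibitem{Eh76} P.~Ehrlich, \emph{Metric deformations of curvature. I}, Geom. Dedicata 5 (1976).
\bibitem{FY92} K.~Fukaya and T.~Yamaguchi, \emph{The fundamental groups of almost non-negatively curved manifolds}, Ann. of Math. 136 (1992).
\bibitem{GH82} R.~Geroch and J.~B. Hartle, \emph{Distorted black holes}, J. Math. Phys. 23 (1982).
\bibitem{GPT98} P.~B. Gilkey, J.~H. Park and W.~Tuschmann, \emph{Invariant metrics of positive Ricci curvature on principal bundles}, Math. Z. 227 (1998).
\bibitem{HNW25} E.~Hupp, A.~Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. 29 (2025).
\bibitem{KW11} V.~Kapovitch and B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
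\bibitem{KRWY24} M.~Khuri, M.~Reiris, G.~Weinstein and S.~Yamada, \emph{Gravitational solitons and complete Ricci flat Riemannian manifolds of infinite topological type}, Pure Appl. Math. Q. 20 (2024).
\bibitem{KN94} D.~Korotkin and H.~Nicolai, \emph{A periodic analog of the Schwarzschild solution}, arXiv:gr-qc/9403029.
\bibitem{La54} M.~Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. 71 (1954).
\bibitem{My87} R.~C. Myers, \emph{Higher-dimensional black holes in compactified space-times}, Phys. Rev. D 35 (1987).
\bibitem{PR18} J.~Pan and X.~Rong, \emph{Ricci curvature and isometric actions with scaling nonvanishing property}, arXiv:1808.02329.
\bibitem{Pe97} G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison Geometry, MSRI Publ. 30 (1997).
\bibitem{Re24} P.~Reiser, \emph{Positive Ricci curvature on twisted suspensions}, arXiv:2401.06587.
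\bibitem{Sc95} G.~Schwarz, \emph{Hodge Decomposition: A Method for Solving Boundary Value Problems}, Lecture Notes in Math. 1607, Springer, 1995.
\bibitem{SY91} J.-P. Sha and D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. 33 (1991).
\end{thebibliography}

\end{document}
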